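# A Bousfield–Kuhn functor for finite spectra, and the space-level generating hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freyd's generating hypothesis predicts that a map of finite spectra is null whenever the induced map of infinite loop spaces is null as a map of spaces. We prove this unconditionally. For each prime $p$ we construct a functor $\Phi$ from pointed spaces to spectra with $\Phi(\Omega^\infty X)\simeq X^\wedge_p$ for all finite spectra $X$. Thus a $p$-complete finite spectrum is functorially determined by the homotopy type of its zeroth space, and even by any connected cover of that space. We deduce that $\Omega^\infty$ is faithful on finite $G$-spectra for every finite group $G$, although the equivariant generating hypothesis is false.

## 1. Introduction

Freyd's generating hypothesis [Fr] says that a map of finite spectra inducing zero on homotopy groups is null. It remains open. We settle the version in which the homotopy groups are replaced by the space that carries them.

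**Problem.** Is $\Omega^\infty$ faithful on the homotopy category of finite spectra? Does the homotopy type of the space $\Omega^\infty X$ determine the $p$-completions of a finite spectrum $X$?

The cells of $X$ may lie in arbitrarily negative dimensions, and no loop structure on $\Omega^\infty X$ is remembered.

### Previous results

- If $X$ is a suspension spectrum, $\Omega^\infty$ detects maps out of $X$ by adjunction. This argument does not survive desuspension.
- Margolis [Ma] and Lin [Li] proved that there are no essential maps from $H\mathbb F_p$ to a finite spectrum. It follows that the *spectrum* $\tau_{\ge n}X$ determines $X^\wedge_p$ and detects maps. This uses the entire infinite loop structure. It also shows that the generating hypothesis implies faithfulness of $\Omega^\infty$, since an essential map stays essential on some connective finite spectrum mapping to its source.
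- Bousfield and Kuhn [Bo, Ku1, Ku2] recover $L_{K(n)}X$ and $L_{T(n)}X$ from the *space* $\Omega^\infty X$, for each $n\ge1$. This is the strongest previous result I know. Faithfulness would follow if the $K(n)$-localizations jointly detected maps of finite spectra. That is predicted by the chromatic splitting conjecture [Ho], and I know no proof of it.
- On Freyd's conjecture itself, Devinatz [De] showed that, at odd primes, a map from a finite spectrum to the sphere which vanishes on homotopy groups is $E(1)$-locally null.
- Bohmann [B] formulated an equivariant generating hypothesis and refuted its rational form for the circle. Ma, Shi, Xu and Zhang [MSXZ] refuted it for every nontrivial finite group. Ma and Xu [MX] refuted algebraic and motivic analogues.

### New results

We work with the $\infty$-categories $\mathcal S_*$ of pointed spaces and $\mathrm{Sp}$ of spectra. Write $S$ for the sphere spectrum and $X_p$ for the $p$-completion of $X$. Let $\mathcal F_p$ be the thick subcategory generated by $S_p$.

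Let $\mathcal C_p$ be the full subcategory of spectra $X$ such that $X_p\in\mathcal F_p$ and $\pi_jX$ is finite for all large $j$. It contains $\mathcal F_p$, the finite spectra, and their $p$-localizations.

**Theorem A.** *For each prime $p$ there is a functor of $\infty$-categories $\Phi:\mathcal S_*\to\mathrm{Sp}$ with these properties.*

1. *$\Phi$ preserves finite products. It inverts every map that is an isomorphism on $\pi_j$ for all large $j$.*
2. *There is an equivalence $\Phi(\Omega^\infty X)\simeq X_p$, natural in $X\in\mathcal C_p$.*

This answers both parts of the Problem.

**Theorem B.** *Let $X$ and $Y$ be finite spectra, and let $f,g:X\to Y$.*

1. *If $\Omega^n\Omega^\infty f$ and $\Omega^n\Omega^\infty g$ are homotopic maps of spaces for some $n\ge0$, then $f\simeq g$.*
2. *The spaces $\Omega^n\Omega^\infty X$ and $\Omega^n\Omega^\infty Y$ are homotopy equivalent for some $n$ if and only if $X_p\simeq Y_p$ for every $p$. If $X$ and $Y$ have finite homology groups, this holds if and only if $X\simeq Y$.*
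3. *If $\Omega^n\Omega^\infty f$ has a homotopy section for some $n$, then so does $f$.*

Part (3) says that the Kahn–Priddy phenomenon [KP], a nonsplit stable map that splits on infinite loop spaces, never occurs between finite spectra.

**Theorem C.** *Let $Y\in\mathcal F_p$.*

1. *For $X\in\mathcal F_p$, the map $\mathrm{Map}(X,Y)\to\mathrm{Map}_*(\Omega^\infty X,\Omega^\infty Y)$ has a retraction, coherently compatible with composition. In particular, $B\mathrm{Aut}(Y)$ is a retract of $B\mathrm{Aut}_*(\Omega^\infty Y)$.*
2. *For every spectrum $E$, the map $[E,Y]\to[\Omega^\infty E,\Omega^\infty Y]$ is injective.*

**Theorem D.** *Let $G$ be a finite group and $f$ a map of finite genuine $G$-spectra. If the map of pointed $G$-spaces $\Omega^n\Omega^\infty f$ is equivariantly null for some $n$, then $f=0$.*

To my knowledge these theorems are new. They do not prove Freyd's conjecture itself, since an essential map of spaces can vanish on homotopy groups.

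### The idea

In the tom Dieck splitting for the circle, which also appears in Bohmann's counterexample, the free summand is shifted up by one degree [B, Lemma 4.1]. For a torus $T$ of rank $k$ the shift is $k$. By the Segal conjecture, $F(BT_+,X_p)$ therefore contains a copy of $\Sigma^kX_p$. For large $k$, a long initial segment of this copy is visible in a stable range of the space $\mathrm{Map}(BT,\Omega^\infty X)$.

The task is to extract this copy using only operations that make sense for an arbitrary space. We truncate to a stable range, divide out everything inflated from quotients of $T$, and take invariants under a finite group of automorphisms of $T$. Finally we let $k$ grow. That last step resembles the Freyd–Bohmann finiteness argument [B, §3], with an ultraproduct in place of a constant subsequence.

## 2. Conventions and quoted results

A spectrum is *$n$-connective* if $\pi_j=0$ for $j<n$. We put $\tau_{[a,b]}=\tau_{\le b}\tau_{\ge a}$. For a pointed space $A$, we write $\tau_{\ge a}A$ for its $(a-1)$-connected cover.

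All groups are discrete. For trivial actions, $E_{hH}=E\wedge BH_+$ and $E^{hH}=F(BH_+,E)$. Group homology and cohomology have coefficients in $\mathbb F_p$ unless indicated.

We use the following standard facts.

- A spectrum whose homotopy groups are finitely generated $\mathbb Z_p$-modules is $p$-complete.
- A $p$-complete spectrum $E$ is $n$-connective if and only if $E/p$ is.
- If $H$ is a finite normal subgroup of $\Gamma$ and $\Gamma$ acts on $E$, the norm $E_{hH}\to E^{hH}$ is a natural $\Gamma/H$-equivariant map [NS, §I.1].

The one deep input is the Segal conjecture, in two forms.

**(S1)** *For an elementary abelian $p$-group $H$ and $E\in\mathcal F_p$, norm followed by inflation gives an equivalence*
$$\bigoplus_{U\le H}E_{h(H/U)}\longrightarrow E^{hH}.$$

For $E=S_p$ this is the theorem of Adams, Gunawardena and Miller [AGM], written using the tom Dieck splitting [LMS, Ch. V]. The general case follows because both sides are exact in $E$.

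**(S2)** *For a finite $p$-group $P$ and a finite genuine $P$-spectrum $Z$, the map $(Z^P)_p\to(Z_p)^{hP}$ is an equivalence.*

This is Carlsson's theorem [Ca]. It is used only for Theorem D.

## 3. The free summand

Fix a prime $p$ and an integer $k\ge2$. Put $q=p^k$, and let $\mathcal O$ be the ring of Witt vectors of $\mathbb F_q$. Define
$$T=\mathcal O[1/p]/\mathcal O\cong(\mathbb Z/p^\infty)^k,\qquad V=T[p]\cong\mathbb F_q.$$

Let $C$ be the kernel of the field norm $\mathbb F_q^\times\to\mathbb F_p^\times$. It is cyclic of order $r=1+p+\dots+p^{k-1}$, which is prime to $p$. It acts on $T$ through Teichmüller representatives. Write $V^*=\mathrm{Hom}(V,\mathbb F_p)$.

**Lemma 3.1.** *$C$ acts trivially on $\Lambda^kV^*$, and $(\mathrm{Sym}^dV^*)^C=0$ for $0<d<k$.*

*Proof.* The determinant of multiplication by $c$ on $\mathbb F_q$ is its norm. This proves the first claim.

After extending scalars to $\mathbb F_q$, the characters of $C$ on $V^*$ are $c\mapsto c^{-p^i}$ for $0\le i<k$. A nonzero invariant of degree $d$ therefore gives integers $a_i\ge0$ with
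$$\sum a_i=d,\qquad r\ \Big|\ \sum a_ip^i.$$
Choose such integers with $d>0$ minimal.

If $a_i\ge p$, subtract $p$ from $a_i$ and add $1$ to $a_{i+1}$, reading indices modulo $k$. Since $p^k\equiv1\pmod r$, this gives a solution of smaller positive degree. Hence all $a_i\le p-1$.

It follows that $\sum a_ip^i=ur$ with $1\le u\le p-1$. By uniqueness of base $p$ expansions, every $a_i$ equals $u$. So $d=uk\ge k$. ∎

Give a spectrum $E$ the trivial action of $T\rtimes C$. Then $E_{hV}$ has a residual action of $(T/V)\rtimes C$. Define exact functors
$$N(E)=(E_{hV})^{h(T/V)},\qquad R(E)=N(E)^{hC}.$$
The next computation is a rank $k$ relative of the Tate orbit lemma [NS, §I.2].

**Lemma 3.2.** *$\pi_kR(H\mathbb F_p)=\mathbb F_p$, and $\pi_jR(H\mathbb F_p)=0$ for all other $j<3k$.*

*Proof.* Let $M=(H\mathbb F_p)^{hV}$. Since $BV$ has finite type, $(H\mathbb F_p)_{hV}$ is the $\mathbb F_p$-linear dual of $M$, equivariantly. Thus $N(H\mathbb F_p)$ is the dual of $M_{h(T/V)}$.

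Consider the map
$$\iota:H^*(V)=\pi_{-*}M\longrightarrow\pi_{-*}M_{h(T/V)}.$$
It is $C$-equivariant and linear over $H^*(T)$. Here $H^*(T)\cong\mathrm{Sym}(V^*)$ equivariantly, with $V^*$ in degree $2$.

Choose a decomposition $T\cong(\mathbb Z/p^\infty)^k$, and let $e_1,\dots,e_k$ be the corresponding basis of $H^1(V)$. We claim that the target of $\iota$ is a free $H^*(T)$-module on $\iota(e_1\cdots e_k)$.

The claim does not involve $C$. By the Künneth theorem it suffices to prove it for one factor, $T=\mathbb Z/p^\infty$. Then $H^*(T)=\mathbb F_p[x]$, and $H^*(V)$ is free over this ring on $1$ and $e$. This includes $p=2$, where $x$ restricts to $e^2$.

The homotopy orbit spectral sequence
$$H_s(T/V;H^t(V))\Longrightarrow\pi_{s-t}M_{h(T/V)}$$
comes from the exhaustive skeletal filtration and converges strongly. It is a module over the Lyndon–Hochschild–Serre spectral sequence of $V\to T\to T/V$. In the latter, $x$ is a permanent cycle. Also $y=d_2e$ generates $H^2(T/V)$, because $H^1(T)=0$.

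Choose generators $\gamma_n\in H_{2n}(T/V)$ with $y\cap\gamma_n=\gamma_{n-1}$, and put $\gamma_{-1}=0$. The classes $\gamma_n\otimes1$ are cycles for degree reasons. The module structure gives
$$d^2(\gamma_n\otimes x^j)=0,\qquad d^2(\gamma_n\otimes ex^j)=\pm\gamma_{n-1}\otimes x^j.$$
So $E^3=E^\infty$ has basis $\{\gamma_0\otimes ex^j\}_{j\ge0}$. This proves the claim.

In rank $k$, the class $\iota(e_1\cdots e_k)$ spans the degree $k$ part of the target. It is fixed by $C$. For odd $p$ this follows from Lemma 3.1, and for $p=2$ every one-dimensional representation is trivial.

Hence $\pi_{k+2d}N(H\mathbb F_p)$ is the dual of $\mathrm{Sym}^dV^*$ as a $C$-module, for $d\ge0$, and all other homotopy groups vanish. Since $p\nmid|C|$, the result follows from Lemma 3.1. ∎

**Proposition 3.3.** *There is a map $\Sigma^kE\to R(E)$, natural in $E\in\mathcal F_p$, whose cofiber is $(n+3k)$-connective whenever $E$ is $n$-connective.*

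*Proof.* **Step 1: connectivity.** Suppose $E$ is $n$-connective and its homotopy groups are finite $p$-groups. Homotopy orbits preserve connectivity, so $E_{hV}=\lim_j(\tau_{\le j}E)_{hV}$. Therefore
$$R(E)=\lim_jR(\tau_{\le j}E).$$
By Lemma 3.2, the layer $R(\Sigma^jH\pi_jE)$ is $(j+k)$-connective. So the tower is eventually constant on each homotopy group, and $R(E)$ is $(n+k)$-connective.

**Step 2: homology.** Put $R_0=R(S_p)$. The spectrum $(S_p)_{hV}$ is $p$-complete, so $R_0$ is too. By Step 1, $R_0/p=R(S/p)$ is $k$-connective. Hence so is $R_0$.

Let $H^{(j)}$ be the $j$-skeleton in a finite type cell structure on $H\mathbb Z$. Since $R$ is exact and $H^{(j)}$ is finite, we have a map
$$(R_0/p)\wedge H^{(j)}\simeq R(H^{(j)}/p)\longrightarrow R(H\mathbb F_p).$$
By Step 1 its cofiber is $(j+1+k)$-connective. Letting $j$ grow gives
$$H_*(R_0;\mathbb F_p)\cong\pi_*R(H\mathbb F_p).$$

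By Lemma 3.2 and the Hurewicz theorem, we may choose $\beta:S^k\to R_0$ generating $H_k(R_0;\mathbb F_p)$. Let $Q$ be the cofiber of its extension $\Sigma^kS_p\to R_0$. Then $Q$ is $p$-complete and bounded below, and its mod $p$ homology vanishes below degree $3k$. Thus $Q$ is $3k$-connective.

**Step 3: naturality.** For $E\in\mathcal F_p$ there are natural maps
$$R_0\wedge E\longrightarrow R(S_p\wedge E)\longrightarrow R(E).$$
The first moves $E$ inside the homotopy limit. The second uses $(S_p\wedge E)_p\simeq E$.

The target is $p$-complete, and the induced map $(R_0\wedge E)_p\to R(E)$ is an equivalence for $E=S_p$. It is therefore an equivalence throughout $\mathcal F_p$. Composing with $\beta\wedge E$ gives the required map. Its cofiber is $(Q\wedge E)_p$, which is $(n+3k)$-connective. ∎

## 4. Removing the other summands

The definition of $N(E)$ uses the spectrum $E$. We now recover its truncations from truncated mapping spectra, using only maps induced by group homomorphisms.

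Let $\mathcal P$ be the poset of subgroups of $V$, with an arrow $U\to W$ when $U\supseteq W$. Its terminal object is $0$. The subposet $\mathcal P'=\mathcal P\setminus\{0\}$ has initial object $V$, so it is contractible. For $D:\mathcal P\to\mathrm{Sp}$, put
$$\operatorname{tcof}D=\operatorname{cofib}\Big(\operatorname*{colim}_{\mathcal P'}D\to D(0)\Big).$$

The group $C$ acts on $\mathcal P$ and preserves $\mathcal P'$. Call $D$ *equivariant* if it is given on the category $\mathcal P\rtimes C$, whose arrows $U\to W$ are the elements $c\in C$ with $cU\supseteq W$. In that case $\operatorname{tcof}D$ has a natural $C$-action.

Such an arrow gives a homomorphism $c^{-1}:T/W\to T/U$. So every spectrum $E$ has an equivariant diagram
$$D_E(W)=E^{h(T/W)}.$$
Applying $(-)^{h(T/V)}$ to the norm $E_{hV}\to E^{hV}$ gives a natural $C$-map $N(E)\to D_E(0)$.

**Proposition 4.1.** *For $E\in\mathcal F_p$ and $a\le b$, the natural $C$-map*
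$$\tau_{[a,b]}N(E)\longrightarrow\tau_{[a,b]}D_E(0)\longrightarrow\operatorname{tcof}(\tau_{[a,b]}D_E)$$
*is an equivalence. Here the diagram is truncated objectwise. Consequently there is a natural equivalence*
$$\big(\operatorname{tcof}\tau_{[a,b]}D_E\big)^{hC}\simeq\tau_{[a,b]}R(E).$$

*Proof.* To check that the map is an equivalence we may forget $C$.

For $U\in\mathcal P$ and a spectrum $Z$, let $F_U(Z)$ be the left Kan extension of $Z$ along $\{U\}\subset\mathcal P$. Its value at $W$ is $Z$ if $U\supseteq W$, and zero otherwise.

If $U\ne0$, the restriction of $F_U(Z)$ to $\mathcal P'$ is again left Kan extended from $U$. Its colimit is $Z$, so $\operatorname{tcof}F_U(Z)=0$. On the other hand, $\operatorname{tcof}F_0(Z)=Z$.

Put $N_U=(E_{h(V/U)})^{h(T/V)}$, so that $N_0=N(E)$. The norm for $V/U\subset T/U$ gives a map $N_U\to D_E(U)$. By adjunction these define a map of diagrams
$$\bigoplus_{U\le V}F_U(N_U)\longrightarrow D_E.\tag{1}$$
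At $W$, this map is obtained by applying $(-)^{h(T/V)}$ to the $T/V$-equivariant map
$$\bigoplus_{W\le U\le V}E_{h(V/U)}\longrightarrow E^{h(V/W)}$$
given by norm followed by inflation. By (S1) for the group $V/W$, the map (1) is an equivalence.

Truncation preserves finite sums, and $\tau_{[a,b]}F_U(Z)\simeq F_U(\tau_{[a,b]}Z)$. Hence
$$\tau_{[a,b]}D_E\simeq\bigoplus_UF_U(\tau_{[a,b]}N_U).$$
Only $U=0$ contributes to the total cofiber. This proves the first assertion.

Finally, $|C|$ is invertible on $N(E)$. So $(-)^{hC}$ takes invariants on homotopy groups and commutes with truncation. ∎

## 5. Proof of Theorem A

### Construction

For $m\ge1$, use the groups of §3 with
$$k=3m,\qquad\text{and put}\qquad a=2m,\quad b=2a-2=4m-2.$$
For a pointed space $B$, define the spectrum
$$\sigma_m(B)=\tau_{\le b}\Sigma^\infty\tau_{\ge a}B.$$

By the Freudenthal theorem, $\pi_j\sigma_m(B)$ is naturally $\pi_jB$ for $a\le j\le b$, and is zero otherwise. Thus $\sigma_m$ preserves finite products. For a spectrum $E$, the counit $\Sigma^\infty\Omega^\infty\tau_{\ge a}E\to\tau_{\ge a}E$ induces a natural equivalence
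$$\sigma_m(\Omega^\infty E)\simeq\tau_{[a,b]}E.\tag{2}$$

For a pointed space $A$, define
$$\Phi_m(A)=\Sigma^{-k}\Big(\operatorname*{tcof}_{W\in\mathcal P}\ \sigma_m\,\mathrm{Map}(B(T/W),A)\Big)^{hC}.$$
The mapping spaces consist of unbased maps and are pointed by the constant map.

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. The ultraproduct
$$\prod\nolimits_{\mathcal U}E_m=\operatorname*{colim}_{I\in\mathcal U}\prod_{m\in I}E_m$$
is an exact functor of the sequence $(E_m)$. Its homotopy groups are the ultraproducts of the groups $\pi_jE_m$. Define
$$\boxed{\ \Phi(A)=\Big(\prod\nolimits_{\mathcal U}\Phi_m(A)\Big)_p\ }$$
Every step in this construction is a functor of $\infty$-categories.

### Property (1)

Every step preserves finite products.

For any space $Z$ there is a fiber sequence
$$\mathrm{Map}(Z,\tau_{\ge a}A)\to\mathrm{Map}(Z,A)\to\mathrm{Map}(Z,\tau_{\le a-1}A).$$
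Its base is $(a-1)$-truncated, so the first map is an isomorphism on $\pi_j$ for $j\ge a$. Hence $\Phi_m(\tau_{\ge2m}A)\simeq\Phi_m(A)$.

A map that is an isomorphism on all high homotopy groups is therefore inverted by $\Phi_m$ for all large $m$. So it is inverted by $\Phi$.

### Property (2)

First let $E\in\mathcal F_p$. We have $\mathrm{Map}(B(T/W),\Omega^\infty E)=\Omega^\infty D_E(W)$. By (2) and Proposition 4.1, there are natural equivalences
$$\Phi_m(\Omega^\infty E)\simeq\Sigma^{-k}\tau_{[a,b]}R(E)\simeq\tau_{[-m,m-2]}\Sigma^{-k}R(E).$$

If $E$ is $n$-connective, Proposition 3.3 gives a natural map $E\to\Sigma^{-k}R(E)$ with $(n+6m)$-connective cofiber. We obtain a natural map
$$\tau_{[-m,m-2]}E\longrightarrow\Phi_m(\Omega^\infty E),$$
which is an equivalence once $5m\ge-n$.

Now consider the natural zigzag
$$E\to\prod\nolimits_{\mathcal U}E\leftarrow\prod\nolimits_{\mathcal U}\tau_{\ge-m}E\to\prod\nolimits_{\mathcal U}\tau_{[-m,m-2]}E\to\prod\nolimits_{\mathcal U}\Phi_m(\Omega^\infty E).$$
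The last three maps are equivalences, because in each fixed degree their components are isomorphisms for all large $m$.

The first map is the diagonal. It is an equivalence mod $p$, because each $\pi_j(E/p)$ is finite and a finite group equals its ultrapower. Completing at $p$ gives a natural equivalence $E\simeq\Phi(\Omega^\infty E)$.

Now let $X\in\mathcal C_p$. It remains to show that $\Phi(\Omega^\infty X)\to\Phi(\Omega^\infty X_p)$ is an equivalence. For large $n$, the spectrum $\tau_{\ge n}X$ has finite homotopy groups, and
$$\tau_{\ge n}X\simeq\tau_{\ge n}(X_p)\times X'$$
with $p$ invertible on $X'$. By property (1), it suffices to show that $\Phi(\Omega^\infty X')=0$.

Each $B(T/W)$ has the $\mathbb Z[1/p]$-homology of a point. So $D_{X'}$ is a constant diagram, as is its truncation. Since $\mathcal P'$ is contractible, the total cofiber vanishes. Thus $\Phi_m(\Omega^\infty X')=0$ for every $m$. This proves Theorem A. ∎

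## 6. Proofs of Theorems B and C

We use $\Omega^n\Omega^\infty X=\Omega^\infty\Sigma^{-n}X$ throughout. These spaces are grouplike, so homotopies between based maps, and homotopy equivalences, can be made based by translation.

**Proof of Theorem B.**

(1) Applying $\Phi$ gives $f_p\simeq g_p$ for every $p$. The group $[X,Y]$ is finitely generated, and $[X_p,Y_p]=[X,Y]\otimes\mathbb Z_p$. Hence $f\simeq g$.

(2) If the spaces are equivalent, applying $\Phi$ gives $\Sigma^{-n}X_p\simeq\Sigma^{-n}Y_p$ for every $p$.

Conversely, for large $n$ we have $\tau_{\ge n}X\simeq\prod_p\tau_{\ge n}(X_p)$, and likewise for $Y$. So equivalences $X_p\simeq Y_p$ give $\tau_{\ge n}X\simeq\tau_{\ge n}Y$, and hence an equivalence of the spaces.

If $X$ has finite homology groups, then $X\simeq\prod_pX_p$. This gives the last assertion.

(3) Let $c:Y\to Z$ be the cofiber of $f$. Since $cf=0$ and $\Omega^n\Omega^\infty f$ has a section, $\Omega^n\Omega^\infty c$ is null. By (1), $c=0$. So $f$ has a section. ∎

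**Proof of Theorem C.**

(1) By Theorem A, the composite $\Phi\Omega^\infty:\mathcal F_p\to\mathrm{Sp}$ is equivalent to the fully faithful inclusion. So $\Phi$ supplies the retractions.

(2) Suppose $u,v:E\to Y$ satisfy $\Omega^\infty u\simeq\Omega^\infty v$. For any map $i:X\to E$ with $X$ finite, both $ui$ and $vi$ are maps in $\mathcal C_p$. Theorem A shows that their completions agree. Since $Y$ is $p$-complete, $ui\simeq vi$. Thus $u-v$ is phantom.

There are no nonzero phantom maps to $Y$. To see this, let $I$ denote Brown–Comenetz duality and put $Z=\Sigma^{-1}S/p^\infty\wedge IY$. The map $Y\to IIY$ is an equivalence mod $p$, so $Y\simeq(IIY)_p\simeq IZ$. Therefore
$$[E,Y]=\mathrm{Hom}(\pi_0(E\wedge Z),\mathbb Q/\mathbb Z).$$
Every element of $\pi_0(E\wedge Z)$ comes from a finite spectrum mapping to $E$. Hence $u-v=0$. ∎

**Remark.** The $p$-adic condition in Theorem B(2) cannot be replaced by integral equivalence. If $\nu$ generates $\pi_3S=\mathbb Z/24$, the cofibers of $\nu$ and $5\nu$ are inequivalent, but all their completions agree. Nor is $\Omega^\infty$ full, as the squaring map of $\Omega^\infty S$ shows.

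## 7. Proof of Theorem D

This proof uses the naturality in Theorem A at the level of $\infty$-categories.

Let $f:X\to Y$ be as in the theorem. After desuspending, assume $n=0$. The hypothesis passes to subgroups. By induction on $|G|$, we may assume that $f$ restricts to zero on every proper subgroup. Since $[X,Y]^G$ is finitely generated, it suffices to prove $f_{(p)}=0$ for each prime $p$.

**Reduction to a $p$-group.** Let $L$ be the smallest normal subgroup of $G$ such that $P=G/L$ is a $p$-group. By Dress [Dr], the $p$-local Burnside ring of $G$ contains an idempotent $e$ whose mark at $K\le G$ is $1$ if $K\supseteq L$, and $0$ otherwise.

The mark of $1-e$ at $G$ is zero, so $1-e$ is a combination of orbits $[G/K]$ with $K$ proper. Each of these annihilates $f$, because $[G/K]f=\mathrm{tr}_K^G\mathrm{res}_K^Gf$. Hence $f_{(p)}=ef_{(p)}$.

Let $\mathcal E$ be the family of subgroups not containing $L$. Comparing geometric fixed points gives $eS_{(p)}\simeq\widetilde E\mathcal E\wedge S_{(p)}$. Taking $L$-fixed points is an equivalence from $G$-spectra concentrated on subgroups containing $L$ to $P$-spectra [LMS, §II.9]. It therefore suffices to show that
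$$\bar f=(ef_{(p)})^L:\bar X\to\bar Y$$
is zero, where $\bar X=(eX_{(p)})^L$ and $\bar Y=(eY_{(p)})^L$.

These are the $p$-localized geometric $L$-fixed points of $X$ and $Y$. So they are $p$-localizations of finite $P$-spectra, and their underlying spectra lie in $\mathcal C_p$. By (S2) and duality,
$$[\bar X,\bar Y]^P\otimes\mathbb Z_p\cong\pi_0\mathrm{Map}_{\mathrm{Fun}(BP,\mathrm{Sp})}(\bar X_p,\bar Y_p).$$
The group $[\bar X,\bar Y]^P$ is finitely generated over $\mathbb Z_{(p)}$. It thus suffices to show that $\bar f_p$ is null in $\mathrm{Fun}(BP,\mathrm{Sp})$.

**Applying $\Phi$.** Take $L$-fixed points of the given nullhomotopy. This shows that $\Omega^\infty(f^L)$ is null in $\mathrm{Fun}(BP,\mathcal S_*)$.

Simply connected covers and their $p$-localizations are functorial. So $\tau_{\ge2}\Omega^\infty(f^L_{(p)})$ is also null in that category. Since $\bar f$ is a retract of $f^L_{(p)}$, the same holds for $\tau_{\ge2}\Omega^\infty\bar f$.

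Now apply $\Phi$ objectwise. By Theorem A, it carries $\tau_{\ge2}\Omega^\infty\bar f$ to $\bar f_p$ in $\mathrm{Fun}(BP,\mathrm{Sp})$. It carries null maps to null maps because $\Phi(*)=0$. Hence $\bar f_p=0$. ∎
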